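\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\vcd}{vcd}
\newcommand{\kk}{\Bbbk}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}

\title[Induced matchings and regularity]{Induced matchings determine regularity\\ up to a doubly logarithmic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a graph with $n$ vertices and induced matching number $\nu\ge1$.
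It is well known that $\reg S/I(G)\ge\nu$. We prove that, over every field,
\[
\reg S/I(G)\le 8\nu\bigl(\log_2\log_2(n/\nu)+25\bigr).
\]
For linearly presented edge ideals, this replaces the logarithmic bound of
Dao, Huneke and Schweig by a doubly logarithmic one. We also prove that the
independence complex of $G$ has total Betti number at most $(n/\nu)^{56\nu}$.
This is optimal up to the constant in the exponent, and it answers a question
of Adiprasito, Nevo and Tancer. Both theorems extend to all hypergraphs with
edges of bounded size.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\kk$ is an arbitrary field, $S=\kk[x_1,\dots,x_n]$, and $\log$
means $\log_2$. For a graph $G$ on the variables, $I(G)\subseteq S$ is its edge
ideal, $\Ind(G)$ is its complex of independent sets, and $\nu(G)$ is the
largest number of edges in an induced matching.

\subsection{Previous results}
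H\`a and Van Tuyl \cite{HVT} studied how the combinatorics of a graph or
hypergraph controls the resolution of its edge ideal. For graphs, the basic
lower bound is Katzman's inequality $\reg S/I(G)\ge\nu(G)$ \cite{Kat}.
H\`a and Van Tuyl extended it to properly-connected hypergraphs, proved that it
is an equality for chordal graphs, and bounded $\reg S/I(G)$ above by the
matching number. Woodroofe \cite{Woo} improved this upper bound using coverings
by co-chordal graphs.

How far from the truth can the lower bound be for a general graph? The question
has mostly been studied when $\nu(G)=1$. Such graphs are called
\emph{gap-free}, and they are exactly the graphs whose edge ideals are linearly
presented. The following is known.

\begin{itemize}
\item Dao, Huneke and Schweig \cite{DHS} proved that
$\reg S/I(G)\le\log_{5/2}n+O(1)$ for gap-free $G$. They also proved this with
the maximum degree in place of $n$.
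\item Constantinescu, Kahle and Varbaro \cite[\S4]{CKV} improved this to
$O(\log\log n)$ under the additional hypothesis that $S/I(G)$ is
Cohen--Macaulay. Their argument uses homology in the top dimension.
\item The regularity of gap-free graphs is unbounded. This comes from
constructions of hyperbolic Coxeter groups \cite{JS,Osa,CKV}.
\item Adiprasito, Nevo and Tancer \cite[Theorem 1.4]{ANT} proved that the total
Betti number of $\Ind(G)$ is at most $n^{O(\log n)}$ for gap-free $G$. They
asked whether it is polynomially bounded, and more generally whether this holds
whenever $\nu(G)$ is bounded \cite[Question 1.6]{ANT}.
\end{itemize}

For general $\nu$, a regularity bound $O(\nu\log n)$ can be deduced from the
known bounds on the number of maximal independent sets \cite{BY,Ale}. We know of
no earlier bound that is $o(\log n)$ for all graphs with a given $\nu\ge1$.

\subsection{New results}

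\begin{mainthm}\label{thm:A}
Let $G$ be a graph with $n$ vertices and $\nu=\nu(G)\ge1$. Then
\[
\nu\ \le\ \reg S/I(G)\ \le\ 8\nu\Bigl(\log\log\frac n\nu+25\Bigr).
\]
\end{mainthm}

So the induced matching number determines the regularity of every edge ideal,
in every characteristic, up to a factor $O(\log\log n)$.

\begin{mainthm}\label{thm:B}
Let $t\ge1$ and $n\ge 2t$ be integers. If $G$ has at most $n$ vertices and
$\nu(G)\le t$, then
\[
\sum_i\dim_\kk\widetilde H_i(\Ind(G);\kk)\le (n/t)^{56t}.
\]
\end{mainthm}

The disjoint union of $t$ cliques of size $\lfloor n/t\rfloor$ gives total Betti
number $(\lfloor n/t\rfloor-1)^t$, which is at least $(n/t)^{t/2}$ when
$n\ge3t$. The maximum is therefore $(n/t)^{\Theta(t)}$, uniformly for $n\ge3t$.
Theorem~\ref{thm:B} answers the question of Adiprasito, Nevo and Tancer in full
(Corollary~\ref{cor:ANT}).

For hypergraphs, induced matchings cannot play the same role. The hypergraph
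with edges $\{w,y_i,z_i\}$, $1\le i\le t$, has no two disjoint edges, yet its
quotient ring has regularity $t+1$. The right invariant also allows variables to
be set equal to $1$. Let $\HH$ be a simple hypergraph, meaning that its edges
have size at least two and none contains another. Its \emph{matching minor
number} $\tau(\HH)$ is the largest $t$ such that setting some variables equal to
$0$ and some equal to $1$ turns $I(\HH)$ into an ideal
$(y_1z_1,\dots,y_tz_t)$ in $2t$ distinct variables. For graphs, $\tau=\nu$.

\begin{mainthm}\label{thm:C}
Put $c_2=4$, and $c_d=d^3\,3^{d-1}$ for $d\ge3$. Let $\HH$ be a simple
hypergraph on $n$ vertices with at least one edge and with all edges of size at
most $d$. Let $\tau=\tau(\HH)$. Then
\[
\tau\ \le\ \reg S/I(\HH)\ \le\ 2c_d\,\tau\Bigl(\log\log\frac n\tau+25\Bigr),
\]
and in every multidegree $\mathbf a$,
\[
\sum_i\beta_{i,\mathbf a}(S/I(\HH))\le (n/\tau)^{14c_d\tau}.
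\]
\end{mainthm}

Section~\ref{sec:cons} gives consequences for syzygies, cohomological dimension
and Coxeter groups. In particular, for gap-free graphs the number of vertices in
Theorem~\ref{thm:A} can be replaced by the clique number, at the cost of an
additive constant. Section~\ref{sec:lattice} treats monomial ideals with no
bound on the degrees. It also shows that the M\"obius function of a $K$-element
lattice is at most $K^{O(\log\log K)}$ in absolute value.

We do not prove that $\log\log$ is the optimal growth rate in
Theorem~\ref{thm:A}. Disjoint unions of the examples in \cite{JS,Osa,CKV} show
that some unbounded function of $n/\nu$ is needed for every $\nu$, but the known
bounds on their sizes are far larger than doubly exponential. We have not
optimized the constants.

\subsection{Method}
All the results come from one inequality, Theorem~\ref{thm:compress}, which
bounds the homology of a complex by that of its small minors.

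A standard way to bound regularity is to delete vertices for as long as some
homology survives, and then pass to the link of a remaining vertex; see, for
example, the trimming procedure of \cite{DHS}. Our new step is to branch over
$q$ remaining vertices and, in each branch, to \emph{reserve} the other $q-1$.
Reserved vertices are never deleted or used later. This keeps different
branches distinguishable to the end.

When $\nu$ is small, there are only $n^{O(\nu)}$ distinguishable outcomes. With
$q\approx\sqrt n$, the process must therefore run out of unreserved vertices
within $O(\nu)$ steps. At that point only $O(\nu\sqrt n)$ vertices remain, and
the homological degree has dropped by only $O(\nu)$. Iterating gives the double
logarithm.

\section{A compression inequality}

A \emph{complex} $\Delta$ on a finite \emph{ground set} $V$ is a nonempty family
of subsets of $V$, called faces, that is closed under taking subsets. Singletons
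need not be faces. A \emph{facet} is a maximal face. Put
\[
b_r(\Delta)=\dim_\kk\widetilde H_{r-1}(\Delta;\kk),\qquad
b(\Delta)=\sum_r b_r(\Delta).
\]
Thus $b_r(\Delta)\le\binom{|V|}r$ and $b_0(\{\emptyset\})=1$. We call $\Delta$
\emph{acyclic} if $b(\Delta)=0$. We write $A+u$ and $A-u$ for $A\cup\{u\}$ and
$A\setminus\{u\}$. We use the standard estimate
\begin{equation}\label{eq:binom}
\binom N{\le z}:=\sum_{0\le j\le z}\binom Nj\le\Bigl(\frac{eN}z\Bigr)^z
\qquad\text{for real } 0<z\le N.
\end{equation}

For a face $\sigma$ and a set $A\subseteq V\setminus\sigma$, the complex
\[
\Delta(\sigma,A)=\{\rho\subseteq A:\ \sigma\cup\rho\in\Delta\}
\]
on the ground set $A$ is a \emph{minor} of $\Delta$, of \emph{size} $|A|$. It is
the link of $\sigma$ in the subcomplex induced on $\sigma\cup A$. A minor of a
minor is a minor. If $\sigma$ is not a face, the same formula gives the empty
family, all of whose Betti numbers are zero.

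Let $I_\Delta$ be the Stanley--Reisner ideal. Hochster's formula gives
\begin{equation}\label{eq:hochster}
\beta_{i,A}(S/I_\Delta)=b_{|A|-i}(\Delta(\emptyset,A)),
\end{equation}
and the Betti numbers in non-squarefree multidegrees vanish. So
$\reg S/I_\Delta$ is the largest $r$ for which an induced subcomplex has
$b_r\neq0$. By Hochster's formula for local cohomology, it is also the largest
$r$ for which a link has $b_r\ne0$. (See
\cite[Corollary 5.12 and Theorem 13.13]{MS}.) Together these give
\begin{equation}\label{eq:reg}
\reg S/I_\Delta=\max\{r:\ b_r(\Gamma)\ne0\text{ for some minor }\Gamma
\text{ of }\Delta\}.
\end{equation}

For $u\in A$, the augmented chain complex of $\Delta(\sigma,A-u)$ is a
subcomplex of that of $\Delta(\sigma,A)$. The quotient is the augmented chain
complex of $\Delta(\sigma+u,A-u)$, shifted by one. Hence
\begin{equation}\label{eq:del}
b_r(\Delta(\sigma,A))\le b_r(\Delta(\sigma,A-u))+b_{r-1}(\Delta(\sigma+u,A-u)).
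\end{equation}

\begin{definition}
A family $\CC$ of subsets of $V$ is \emph{separating} for $\Delta$ if, for every
non-acyclic minor $\Delta(\sigma,A)$, some $C\in\CC$ contains $\sigma$ and is
disjoint from $A$.
\end{definition}

\begin{theorem}\label{thm:compress}
Let $q\ge2$ and $s\ge1$ be integers. Let $\Delta$ be a complex on an $n$-element
ground set, and suppose that it has a separating family $\CC$ with $|\CC|<q^s$.
Let $B_i$ be the maximum of $b_i(\Gamma)$ over the minors $\Gamma$ of $\Delta$
of size at most $sq$. Then, for every $r$,
\[
b_r(\Delta)\le\sum_{j=0}^{s-1}\binom nj B_{r-j}.
\]
\end{theorem}

\begin{proof}
The bookkeeping is modelled on the inductive proof of the Sauer--Shelah lemma.
Fix $r$. For $0\le i\le s$ and $a\ge0$, put
\[
T_i(a)=\sum_{j=0}^{s-1-i}\binom aj B_{r-i-j}.
\]
Then $T_s(a)=0$. For $i<s$ we have $T_i(a)\ge B_{r-i}$, and Pascal's identity
gives
\begin{equation}\label{eq:pascal}
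T_i(a)=T_i(a-1)+T_{i+1}(a-1)\qquad(a\ge1).
\end{equation}
Call a pair $(\sigma,A)$ of disjoint sets, with $|\sigma|=i\le s$, \emph{heavy}
if
\[
b_{r-i}(\Delta(\sigma,A))>T_i(|A|).
\]
In that case $\sigma$ is a face and $\Delta(\sigma,A)$ is not acyclic. Suppose
that the theorem fails, so that $(\emptyset,V)$ is heavy.

We build a complete $q$-ary tree of depth $s$. Each node at depth $i$ carries a
triple $(\sigma,A,P)$ such that
\[
|\sigma|=i,\qquad(\sigma,A)\text{ is heavy},\qquad P\subseteq A,\qquad
|P|=i(q-1).
\]
The elements of $P$ are the reserved ones. The root carries
$(\emptyset,V,\emptyset)$.

Consider a node $(\sigma,A,P)$ at depth $i<s$. Choose an inclusion-minimal set
$A'$ such that $P\subseteq A'\subseteq A$ and $(\sigma,A')$ is heavy, and put
$a=|A'|$. Since $b_{r-i}(\Delta(\sigma,A'))>B_{r-i}$, we have $a>sq$. We can
therefore choose a $q$-element set $Q\subseteq A'\setminus P$.

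For each $u\in Q$, the pair $(\sigma,A'-u)$ is not heavy, by minimality. So
\eqref{eq:del} and \eqref{eq:pascal} give
\[
b_{r-i-1}(\Delta(\sigma+u,A'-u))>T_i(a)-T_i(a-1)=T_{i+1}(a-1).
\]
Thus $(\sigma+u,A'-u)$ is heavy. Give the node the $q$ children
\[
\bigl(\sigma+u,\ A'-u,\ P\cup(Q-u)\bigr),\qquad u\in Q.
\]
This completes the construction. Along every branch, $\sigma$ and $P$ only grow.

For each leaf $(\sigma,A,P)$, choose $C\in\CC$ containing $\sigma$ and disjoint
from $A$. Then $C$ is disjoint from $P$. Take two distinct leaves. At their last
common ancestor they follow the children indexed by two distinct elements
$u,u'\in Q$. The element $u$ lies in the set $\sigma$ of the first leaf and in
the set $P$ of the second. So $u$ belongs to the set $C$ chosen for the first
leaf, but not to the one chosen for the second. The $q^s$ leaves thus give
distinct members of $\CC$, contradicting $|\CC|<q^s$.
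\end{proof}

We now iterate this inequality.

\begin{definition}
Let $p\ge1$ be an integer. A complex is \emph{$p$-tame} if, for every integer
$N\ge p$, each of its minors of size at most $N$ has a separating family with
fewer than $(6N/p)^p$ members.
\end{definition}

\begin{proposition}\label{prop:iterate}
Let $\Delta$ be $p$-tame, let $x\ge2$ be real, and let $\Gamma$ be a minor of
$\Delta$ of size at most $xp$. Then
\[
b_r(\Gamma)=0\quad\text{for }r>2p(\log\log x+25),
\qquad\text{and}\qquad b(\Gamma)\le x^{14p}.
\]
\end{proposition}

\begin{proof}
If $x\le48$, then $b_r(\Gamma)=0$ for $r>48p$. Also
$b(\Gamma)\le2^{xp}\le x^{14p}$, because $x\le14\log x$ on $[2,48]$. So assume
that $x>48$.

For $k\ge0$ put $N_k=24p\cdot2^{2^k}$. Let $f_k(r)$ be the maximum of $b_r$ over
the minors of $\Delta$ of size at most $N_k$, and put
\[
R_k=\max\{r:f_k(r)\ne0\},\qquad F_k=\sum_r f_k(r).
\]
Since $f_0(r)\le\binom{48p}r$, we have $R_0\le48p$ and $F_0\le2^{48p}$.

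For $k\ge1$, take $s=2p$ and $q=12\cdot2^{2^{k-1}}$. Then $q^s=(6N_k/p)^p$ and
$sq=N_{k-1}$. Theorem~\ref{thm:compress}, applied to each minor of size at most
$N_k$, gives
\[
f_k(r)\le\sum_{j=0}^{2p-1}\binom{N_k}j f_{k-1}(r-j).
\]
Hence $R_k\le R_{k-1}+2p$. By \eqref{eq:binom} and $12e<2^6$, it also gives
$\log F_k\le\log F_{k-1}+2p(2^k+6)$. Summing, we get
\[
R_k\le2p(k+24),\qquad
\log F_k\le p(44+4\cdot2^k+12k)\le14p(2^{k-1}+4),
\]
where the last step uses $4(k-1)\le2^k$.

Choose the least $k$ with $xp\le N_k$. Then $k\ge1$ and $x>24\cdot2^{2^{k-1}}$.
So $\log x>2^{k-1}+4$ and $k<\log\log x+1$. Both assertions follow.
\end{proof}

\section{Separating families for hypergraphs}

Call the minimal nonfaces of a complex its \emph{edges}. Say that the complex
has \emph{rank at most $d$} if every edge has at most $d$ elements. Singleton
edges are allowed. Every nonface of $\Delta(\sigma,A)$ contains a nonface of the
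form $E\setminus\sigma$, where $E\subseteq\sigma\cup A$ is an edge of $\Delta$.
So passing to a minor does not increase the rank.

Let $\tau(\Delta)$ be the largest $t$ such that $\Delta$ has a minor of size
$2t$ whose edges are $t$ disjoint pairs. Passing to a minor does not increase
$\tau$ either. If $I_\Delta=I(\HH)$, then $\tau(\Delta)=\tau(\HH)$.

\subsection{Intersections of few facets}
Applying \eqref{eq:del} successively to all elements outside a set $Q$ gives the
following.

\begin{lemma}\label{lem:restrict}
If $\Delta$ is not acyclic and $Q\subseteq V$, then $\Delta(\rho,Q)$ is not
acyclic for some face $\rho\subseteq V\setminus Q$.\qed
\end{lemma}

For $d=2$, the first assertion of the next lemma also follows from Barmak's
theorem on star clusters \cite{Bar}.

\begin{lemma}\label{lem:facets}
Let $\Delta$ have rank at most $d$, where $d\ge1$.
\begin{enumerate}
\item If $\Delta$ is not acyclic, then it has $d$ facets, not necessarily
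distinct, with empty intersection.
\item The sets $J_1\cap\dots\cap J_d$, where $J_1,\dots,J_d$ are facets, form a
separating family for $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following observation twice. If $F$ is a facet of $\Delta(\sigma,A)$
and $J$ is a facet of $\Delta$ containing $\sigma\cup F$, then $J\cap A=F$.

(1) We use induction on $d$. A complex of rank at most one is a simplex, so it
is acyclic unless it equals $\{\emptyset\}$. Let $d\ge2$ and choose any facet
$J_1$. By Lemma~\ref{lem:restrict}, some minor $\Delta(\rho,J_1)$ is not
acyclic. Since $J_1$ is a face, every edge of $\Delta$ inside $\rho\cup J_1$
meets $\rho$. So this minor has rank at most $d-1$. By induction it has facets
$F_2,\dots,F_d$ with empty intersection. Extend each $\rho\cup F_i$ to a facet
$J_i$ of $\Delta$. Then $J_i\cap J_1=F_i$, so $J_1\cap\dots\cap J_d=\emptyset$.

(2) Let $\Delta(\sigma,A)$ be non-acyclic. By (1) it has facets $F_1,\dots,F_d$
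with empty intersection. Extend each $\sigma\cup F_i$ to a facet $J_i$ of
$\Delta$. Then $J_1\cap\dots\cap J_d$ contains $\sigma$ and is disjoint
from $A$.
\end{proof}

\subsection{Counting facets}
Polynomial bounds on the number of facets for fixed $\tau$ are due to Balas and
Yu \cite{BY} and Alekseev \cite{Ale} for graphs, and to Yolov \cite{Yol} for
hypergraphs of bounded rank. We need a version that depends on the ratio
$n/\tau$, so we give a full proof. The recursion in Step 1 and the random
selection in Step 2 follow the ideas of \cite{Ale,Yol}.

\begin{lemma}\label{lem:count}
Let $\Delta$ be a complex on $n$ elements, of rank at most $d$, with
$\tau(\Delta)\le t$. Here $d\ge2$ and $t\ge1$ are integers. Put $m=t$ if $d=2$,
and $m=3^{d-1}t$ otherwise. Then the number of facets of $\Delta$ is at most
\[
\binom n{\le dm}\binom d2^m.
\]
\end{lemma}

\begin{proof}
A \emph{configuration} in $\Delta$ consists of a set $\sigma\subseteq V$ and a
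family $\Pi$ of disjoint two-element subsets of $V\setminus\sigma$, called its
pairs, with the following properties. Here $U=\sigma\cup\bigcup\Pi$.
\begin{enumerate}
\item[(i)] Every subset of $U$ containing no pair is a face.
\item[(ii)] For each $\pi\in\Pi$, some nonface inside $U$ contains $\pi$ and no
other pair.
\item[(iii)] $|\sigma|\le(d-2)|\Pi|$.
\end{enumerate}
By (i), the nonface in (ii) can be taken to be an edge, which we denote by
$E_\pi$.

\smallskip
\emph{Step 1. There is an injection $J\mapsto(\sigma_J,\Pi_J)$ from facets to
configurations such that $\sigma_J\subseteq J$.}

We prove this for all complexes of rank at most $d$, by induction on $|V|$. If
$V=\emptyset$, use $(\emptyset,\emptyset)$. Otherwise fix $v\in V$ and a linear
order on the edges of $\Delta$, and put $\Delta_0=\Delta(\emptyset,V-v)$.

Let $J$ be a facet of $\Delta$. If $J-v$ is a facet of $\Delta_0$, assign to $J$
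the configuration of $J-v$ in $\Delta_0$. This is a configuration in $\Delta$
that does not involve $v$. The assignment is injective on these facets, because
$J\mapsto J-v$ is injective on facets.

Otherwise $v\in J$, and we can choose $w\notin J$ such that $J-v+w$ is a face.
Let $E$ be the first edge contained in $J+w$. Both $v$ and $w$ belong to $E$.
Consider the complex
\[
\Delta_{E,w}=\Delta(E-v,V\setminus E)\cap\Delta(E-w,V\setminus E)
\]
on $V\setminus E$. It has rank at most $d$. It contains $J\setminus E$, because
$J$ and $J-v+w$ are faces. Since $J$ is a facet of $\Delta$, the set
$J\setminus E$ is a facet of $\Delta_{E,w}$. Let $(\sigma',\Pi')$ be its
configuration, using one fixed injection for each choice of $(E,w)$. Put
\[
\sigma_J=\sigma'\cup(E-v-w),\qquad\Pi_J=\Pi'\cup\{\{v,w\}\}.
\]

Clearly $\sigma_J\subseteq J$, and (iii) holds. For (i), take a subset of $U$
containing no pair. Its part outside $E$ is a face of $\Delta_{E,w}$, and its
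part inside $E$ omits $v$ or $w$. So it is a face of $\Delta$. For (ii), the
edge $E$ serves for $\{v,w\}$. If a nonface $\rho$ of $\Delta_{E,w}$ serves for
$\pi\in\Pi'$, then one of $\rho\cup(E-v)$ and $\rho\cup(E-w)$ is a nonface of
$\Delta$, and it serves for $\pi$.

These configurations involve $v$, so they differ from those assigned earlier.
Suppose that two facets $J,J^*$ of this second kind receive the same
configuration. They use the same $w$, namely the partner of $v$. Let $E,E^*$ be
their edges. We have $E-v-w\subseteq\sigma_J=\sigma_{J^*}\subseteq J^*$ and
$v\in J^*$, so $E\subseteq J^*+w$. Symmetrically, $E^*\subseteq J+w$. Each edge
was chosen first in the order, so $E=E^*$. The inductive injection now gives
$J\setminus E=J^*\setminus E$, and hence $J=J^*$.

\smallskip
\emph{Step 2. Every configuration has $|\Pi|\le m$.}

If $d=2$, then $\sigma=\emptyset$ and the edges of $\Delta(\emptyset,U)$ are
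exactly the pairs. So $|\Pi|\le t$.

In general, for each pair independently choose one of three options with equal
probability: keep the pair, add its first element to $\sigma$, or add its second
element to $\sigma$. Let $\sigma^+$ be the enlarged set, which is a face by (i).
Call $\pi$ \emph{successful} if it is kept and
$E_\pi\setminus\pi\subseteq\sigma^+$. The set $E_\pi\setminus\pi$ has at most
$d-2$ elements and contains no pair. So $\pi$ is successful with probability at
least $3^{-(d-1)}$, and some outcome has at least $3^{-(d-1)}|\Pi|$ successful
pairs.

Let $A$ be their union. Each successful pair is a nonface of
$\Delta(\sigma^+,A)$. By (i), each subset of $A$ containing no pair is a face of
this minor. Its edges are thus exactly the successful pairs, and so
$3^{-(d-1)}|\Pi|\le t$.

\smallskip
\emph{Step 3. Counting configurations.}

By (iii) and Step 2, $|U|\le dm$. Given $U$, we can recover $\Pi$ one pair at a
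time. Suppose that $\Pi_0\subseteq\Pi$ has been found. If every edge inside $U$
contains a member of $\Pi_0$, then $\Pi_0=\Pi$ by (ii), and we stop. Otherwise
take the first edge inside $U$ that contains no member of $\Pi_0$. By (i), one
of its at most $\binom d2$ two-element subsets is a new member of $\Pi$.

So $\Pi$ is a leaf of a search tree that depends only on $U$, has depth at most
$m$, and has at most $\binom d2$ children at each node. This leaves at most
$\binom d2^m$ possibilities for $\Pi$. Finally, $U$ and $\Pi$ determine
$\sigma$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proposition}\label{prop:tame}
Let $d\ge2$ and $t\ge1$ be integers. If $\Delta$ has rank at most $d$ and
$\tau(\Delta)\le t$, then $\Delta$ is $c_dt$-tame. In particular, $\Ind(G)$ is
$4t$-tame whenever $\nu(G)\le t$.
\end{proposition}

\begin{proof}
Put $p=c_dt$, let $N\ge p$, and put $y=N/p\ge1$. By Lemmas~\ref{lem:facets}
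and~\ref{lem:count}, a minor of size at most $N$ has a separating family with at
most
\[
K=\binom N{\le dm}^d\binom d2^{dm}
\]
members. If $d=2$, then $m=t$ and $p=4t$, so \eqref{eq:binom} gives
\[
K\le\Bigl(\frac{eN}{2t}\Bigr)^{4t}=(2ey)^p<(6y)^p.
\]
If $d\ge3$, then $p=d^3m$, so $N/(dm)=d^2y$. Using $\binom d2\le2^d$ and
$2ed^2<6^d$, we get
\[
K\le(2ed^2y)^{d^2m}<(6y)^{d^3m}=(6y)^p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}]
For Theorem~\ref{thm:C}, let $\Delta$ be the complex with $I_\Delta=I(\HH)$.
Note that $1\le\tau\le n/2$. A minor of size $2\tau$ whose edges are $\tau$
disjoint pairs is the boundary of a cross-polytope, and so has $b_\tau=1$. The
lower bound follows from \eqref{eq:reg}.

By Proposition~\ref{prop:tame}, $\Delta$ is $p$-tame for $p=c_d\tau$. Take
$x=n/\tau\ge2$. Every minor has size at most $n\le xp$, so
Proposition~\ref{prop:iterate} applies to all minors. Its two conclusions give
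the two upper bounds, by \eqref{eq:reg} and \eqref{eq:hochster}.

Theorem~\ref{thm:A} is the case $d=2$. Theorem~\ref{thm:B} follows from the same
two propositions, with $p=4t$ and $x=n/t$.
\end{proof}

\section{Consequences for graphs}\label{sec:cons}

For a graph $H$, let $b_H(n)$ be the largest total Betti number of the clique
complex of a graph with at most $n$ vertices and no induced copy of $H$.
Question~1.6 of \cite{ANT} asks whether $b_H(n)$ is polynomially bounded for
$H=K_{2,\dots,2,1,\dots,1}$.

\begin{corollary}\label{cor:ANT}
If $H$ is complete multipartite with $h\ge2$ parts, each of size at most two,
then $b_H(n)\le n^{56(h-1)}$ for $n\ge2h$. Consequently, for every graph $H$,
the function $b_H(n)$ is either polynomially bounded or grows exponentially.
\end{corollary}

\begin{proof}
The graph $H$ is an induced subgraph of the complement of $h$ disjoint edges. So
the complement of a graph with no induced $H$ has $\nu\le h-1$, and
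Theorem~\ref{thm:B} applies. If $H$ has a single part of size at most two, then
$b_H(n)\le1$. For all other $H$, \cite[Theorem 1.2]{ANT} gives
$\lim b_H(n)^{1/n}>1$.
\end{proof}

The next two bounds do not involve the number of variables.

\begin{corollary}
Let $I\ne0$ be generated by quadratic monomials, and put
$t=\max\{i:\beta_{i,2i}(S/I)\ne0\}$. If $i\ge1$ and $\beta_{i,j}(S/I)\ne0$, then
\[
j\le i+8t\bigl(\log\log(2i)+25\bigr).
\]
\end{corollary}

\begin{proof}
Polarization preserves graded Betti numbers, so assume that $I=I(G)$. Then
$\beta_{i,2i}(S/I)$ counts the induced matchings of size $i$
\cite[Lemma 2.2]{Kat}, so $t=\nu(G)$. By \eqref{eq:hochster}, some minor of
$\Ind(G)$ of size $j$ has $b_{j-i}\ne0$. The Taylor resolution gives $j\le2i$.
Apply Proposition~\ref{prop:iterate} with $p=4t$ and $x=2i$.
\end{proof}

\begin{corollary}\label{cor:omega}
If $G$ is gap-free with clique number $\omega\ge2$, then
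\[
\reg S/I(G)\le8\log\log\omega+213.
\]
\end{corollary}

\begin{proof}
Let $r=\reg S/I(G)\ge1$, and let $F$ be a minimal induced subgraph with
$b_r(\Ind(F))\ne0$. By \eqref{eq:del}, the link of every vertex of $\Ind(F)$ is
non-acyclic. We claim that every independent set $J$ of $F$ has $|J|\le\omega$.

We may assume that $|J|\ge2$. For $u\in J$, apply Lemma~\ref{lem:restrict} to
the link of $u$, with $Q=J-u$. We obtain an independent set $\rho+u$ such that
the minor $\Ind(F)(\rho+u,Q)$ is not acyclic. This minor is the simplex on the
vertices of $Q$ that have no neighbor in $\rho$. Hence every vertex of $Q$ has a
neighbor in $\rho$.

Since $\rho$ and $Q$ are independent and $F$ is gap-free, the neighborhoods in
$Q$ of the vertices of $\rho$ form a chain. So a single vertex $w_u\in\rho$ is
adjacent to all of $J-u$, and it is not adjacent to $u$. For distinct
$u,v\in J$, the edges $w_uv$ and $w_vu$ are disjoint. They do not form an induced
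matching, so $w_u$ and $w_v$ are adjacent. The vertices $w_u$ thus form a clique
of size $|J|$, which proves the claim.

By Wagon's theorem \cite{Wag}, a gap-free graph with clique number at most
$\omega$ has chromatic number at most $\binom{\omega+1}2$. So $F$ has at most
$\omega\binom{\omega+1}2\le\omega^3$ vertices. Apply Theorem~\ref{thm:A} to $F$
and use $8\log3<13$.
\end{proof}

The bounds in the next corollary were previously logarithmic: see \cite{DHS} for
(1), and \cite{CKV} for the hyperbolic case of (2).

\begin{corollary}
Let $n\ge2$.
\begin{enumerate}
\item Let $I\subseteq S$ be a squarefree monomial ideal of height two such that
$S/I$ satisfies Serre's condition $(S_2)$. Then the cohomological dimension of
$I$, which equals $\pd S/I$, is at most $8\log\log n+201$.
\item Let $W$ be a right-angled Coxeter group with $n$ generators and no
subgroup $\mathbb Z^{t+1}$, where $t\ge1$. Then $\vcd W\le8t(\log\log n+25)$. In
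particular, $\vcd W=O(\log\log n)$ if $W$ is hyperbolic.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By theorems of Yanagawa and Terai (see \cite[\S2]{DHS}), the Alexander dual
of $I$ is $I(G)$ for a gap-free graph $G$, and $\pd S/I=\reg S/I(G)+1$.

(2) Let $G$ join the generators that do not commute. An induced matching of size
$\nu$ generates a product of $\nu$ infinite dihedral groups, so $\nu(G)\le t$. By
\cite[\S5]{CKV}, $\vcd W$ is the maximum of $\reg S/I(G)$ over all fields.

In both cases Theorem~\ref{thm:A} finishes the proof.
\end{proof}

\begin{remark}
The recent proof of the Nevo--Peeva conjecture in the preprint \cite{Dup} gives
$\reg I(G)^s=\max\{2s,\reg I(G)+s-1\}$ for gap-free $G$. Combined with
Corollary~\ref{cor:omega}, this formula shows that $I(G)^s$ has a linear
resolution as soon as $s\ge8\log\log\omega+213$. Nothing else in this paper
depends on \cite{Dup}.
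\end{remark}

\section{Arbitrary monomial ideals and lattices}\label{sec:lattice}

Let $I$ be a nonzero proper monomial ideal with $g$ minimal generators. Let
$\delta(I)$ be the largest size of a set of minimal generators none of which
divides the least common multiple of the others. Such a set has a minimal Taylor
resolution, of length $\delta(I)$. For a hypergraph, $\delta$ is the largest size
of a family of edges in which every edge has a vertex lying in no other edge of
the family. In the language of \cite{HVT}, every edge of the family is a
$v$-leaf of it.

\begin{theorem}
With $\delta=\delta(I)$, we have
$\pd S/I\le1+2\delta\bigl(\log\log(2g/\delta)+25\bigr)$.
\end{theorem}

\begin{proof}
Let $\mathbf m\neq1$ be a least common multiple of minimal generators. Let $V$
be the set of minimal generators dividing $\mathbf m$, and put
$\Delta=\{\rho\subseteq V:\lcm\rho\ne\mathbf m\}$. After tensoring with $\kk$,
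the degree $\mathbf m$ part of the Taylor complex is the chain complex of the
full simplex on $V$ relative to $\Delta$. Hence
$\beta_{i,\mathbf m}(S/I)=b_{i-1}(\Delta)$. By Proposition~\ref{prop:iterate}
with $x=2g/\delta$, it suffices to show that $\Delta$ is $\delta$-tame.

Let $\Gamma=\Delta(\sigma,A)$ have size at most $N$, where $N\ge\delta$. For
$\rho\subseteq A$ put
\[
C_\rho=\{a\in A:\ a\text{ divides }\lcm(\sigma\cup\rho)\}\supseteq\rho.
\]
If $a\in A'\cap C_\rho$, then the minor $\Gamma(\rho,A')$ is a cone with apex
$a$, and so is acyclic. The sets $C_\rho$ therefore form a separating family for
$\Gamma$.

Choose $\rho'\subseteq\rho$ minimal with
$\lcm(\sigma\cup\rho')=\lcm(\sigma\cup\rho)$. No member of $\rho'$ divides the
least common multiple of the others, so $|\rho'|\le\delta$. Since
$C_\rho=C_{\rho'}$, the family has at most
$\binom N{\le\delta}<(6N/\delta)^\delta$ members.
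\end{proof}

Stanley asked how large the M\"obius function of a $K$-element lattice can be;
see \cite{Zie}. Subspace lattices give $K^{2-o(1)}$. We know of no earlier upper
bound better than $K^{O(\log K)}$.

\begin{theorem}
Let $L$ be a lattice with $K\ge2$ elements. The total Betti number of the order
complex of $L\setminus\{\hat0,\hat1\}$, and hence $|\mu_L(\hat0,\hat1)|$, is at
most
\[
(2K)^{2\log\log K+9}.
\]
\end{theorem}

\begin{proof}
By the crosscut theorem \cite[Theorem 10.8]{Bjo}, the order complex is homotopy
equivalent to the complex $\Delta$ of sets of atoms whose join is not $\hat1$.
If $A$ contains an atom below the join of $\sigma$, then $\Delta(\sigma,A)$ is a
cone. So the sets $\{\text{atoms below }y\}$, for $y\in L$, form a separating
family for $\Delta$. Intersecting them with the ground set of any minor gives a
separating family for that minor, with at most $K$ members.

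Choose the integer $h$ with $K<2^h\le2K$, and put $N_k=h\,2^{2^k}$. Define $F_k$
from these sizes as in the proof of Proposition~\ref{prop:iterate}. Then
$F_0\le2^{2h}$. For $k\ge1$, take
\[
z=h/2^{k-1},\qquad s=\lceil z\rceil,\qquad q=2^{2^{k-1}}.
\]
Then $q^s\ge2^h>K$, $sq\le N_{k-1}$ and $s-1\le z$. Theorem~\ref{thm:compress}
and \eqref{eq:binom} give
\[
\log F_k-\log F_{k-1}\le z\log\frac{eN_k}z=2h+h\,\frac{k-1+\log e}{2^{k-1}}.
\]
The fractions on the right sum to $2+2\log e<5$ over $k\ge1$. Hence
$\log F_k\le(2k+7)h$. Since $L$ has at most $K$ atoms, taking
$k=\lceil\log\log K\rceil$ gives $b(\Delta)\le F_k\le(2K)^{2\log\log K+9}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANT} K.~Adiprasito, E.~Nevo and M.~Tancer,
\emph{On Betti numbers of flag complexes with forbidden induced subgraphs},
Math. Proc. Cambridge Philos. Soc. \textbf{168} (2020); arXiv:1602.01761.

\bibitem{Ale} V.~E.~Alekseev,
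\emph{An upper bound for the number of maximal independent sets in a graph},
Discrete Math. Appl. \textbf{17} (2007).

\bibitem{BY} E.~Balas and C.~S.~Yu,
\emph{On graphs with polynomially solvable maximum-weight clique problem},
Networks \textbf{19} (1989).

\bibitem{Bar} J.~A.~Barmak,
\emph{Star clusters in independence complexes of graphs},
Adv. Math. \textbf{241} (2013).

\bibitem{Bjo} A.~Bj\"orner,
\emph{Topological methods}, in Handbook of Combinatorics, Elsevier, 1995.

\bibitem{CKV} A.~Constantinescu, T.~Kahle and M.~Varbaro,
\emph{Linear syzygies, hyperbolic Coxeter groups and regularity},
Compos. Math. \textbf{155} (2019); arXiv:1705.01802.

\bibitem{DHS} H.~Dao, C.~Huneke and J.~Schweig,
\emph{Bounds on the regularity and projective dimension of ideals associated to
graphs}, J. Algebraic Combin. \textbf{38} (2013); arXiv:1110.2570.

\bibitem{Dup} L.~A.~Dupont Garc\'ia,
\emph{A proof of the Nevo--Peeva conjecture: Exact regularity and linear powers
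of gap-free edge ideals}, arXiv:2611.33501.

\bibitem{HVT} H.~T.~H\`a and A.~Van Tuyl,
\emph{Monomial ideals, edge ideals of hypergraphs, and their graded Betti
numbers}, J. Algebraic Combin. \textbf{27} (2008).

\bibitem{JS} T.~Januszkiewicz and J.~\'Swi\c{a}tkowski,
\emph{Hyperbolic Coxeter groups of large dimension},
Comment. Math. Helv. \textbf{78} (2003).

\bibitem{Kat} M.~Katzman,
\emph{Characteristic-independence of Betti numbers of graph ideals},
J. Combin. Theory Ser. A \textbf{113} (2006).

\bibitem{MS} E.~Miller and B.~Sturmfels,
\emph{Combinatorial Commutative Algebra}, Springer, 2005.

\bibitem{Osa} D.~Osajda,
\emph{A construction of hyperbolic Coxeter groups},
Comment. Math. Helv. \textbf{88} (2013).

\bibitem{Wag} S.~Wagon,
\emph{A bound on the chromatic number of graphs without certain induced
subgraphs}, J. Combin. Theory Ser. B \textbf{29} (1980).

\bibitem{Woo} R.~Woodroofe,
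\emph{Matchings, coverings, and Castelnuovo--Mumford regularity},
J. Commut. Algebra \textbf{6} (2014); arXiv:1009.2756.

\bibitem{Yol} N.~Yolov,
\emph{Blocker size via matching minors},
Discrete Math. \textbf{341} (2018).

\bibitem{Zie} G.~M.~Ziegler,
\emph{Posets with maximal M\"obius function},
J. Combin. Theory Ser. A \textbf{56} (1991).

\end{thebibliography}

\end{document}
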